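\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\bC{\mathbb C}
\newcommand\bF{\mathbb F}
\newcommand\bZ{\mathbb Z}
\newcommand\fg{\mathfrak g}
\newcommand\ft{\mathfrak t}
\newcommand\CB{\mathcal B}
\newcommand\CS{\mathcal S}
\newcommand\bx{\mathbf x}
\newcommand\one{\mathbf 1}
\newcommand\sH{\mathsf H}
\newcommand\sP{\mathsf P}
\newcommand\sZ{\mathsf Z}
\newcommand\sD{\mathsf D}
\newcommand\FT{\mathsf{FT}}
\newcommand\res{\mathsf{res}}
\newcommand\ch{\mathsf{ch}}
\newcommand\sgn{\mathsf{sgn}}
\newcommand\sg{\operatorname{sg}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ep{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

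\begin{document}

\title[Elliptic fake degrees and the exotic Fourier transform]{Elliptic fake degrees, Slodowy slices, and the exotic Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Ciubotaru and Opdam which expresses formal degrees of unipotent discrete series through elliptic fake degrees. The proof is uniform. It applies to every unipotent class and every semisimple $p$-adic group that splits over an unramified extension. For $Sp(2n)$ and $SO(2n)$ we also prove the stronger conjecture of Aubert, Ciubotaru and Romano, that the elliptic Fourier transform commutes with restriction to maximal compact subgroups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} Lusztig's exotic Fourier transform \cite{L1} converts the fake degrees of a Weyl group into the degrees of unipotent characters of a finite reductive group. Ciubotaru and Opdam \cite[Conjecture 4.9]{CO1} proposed a $p$-adic analogue, for split adjoint groups and distinguished unipotent classes, and checked it for the exceptional groups by means of tables. In this paper we prove their conjecture and remove both restrictions (Theorem \ref{t:formal} and Corollary \ref{c:fourier}). The main step is Theorem \ref{t:slice}, which identifies an elliptic pairing of Springer representations with the adjoint gamma factor. Its proof uses no classification.

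The conjecture is the value at the identity of a finer statement: a Fourier transform on elliptic unipotent representations should restrict to Lusztig's transform on every maximal compact subgroup. This was formulated in \cite{CO2,Ci} and, in general, in \cite{ACR1}. It is known for $SO(2n+1)$ by the work of M\oe glin and Waldspurger \cite{MW,W2}, for $G_2$ \cite{CO2}, and for $SL(n)$, $PGL(n)$ and $Sp(4)$ \cite{ACR1}. For adjoint exceptional groups it is known at the hyperspecial subgroup \cite{Ci}. The recent paper \cite{ACR2} extends the conjecture to non-elliptic parameters, with proofs in type $A$ cases and for $G_2$. We prove the conjecture of \cite{ACR1} for $Sp(2n)$ and $SO(2n)$, for all $n$ (Theorem \ref{t:classical}). The argument does not use endoscopy. With the parametrization normalized as in section \ref{ss:llc}, no roots of unity are needed.

We do not prove the conjecture of \cite{ACR1} for the other isogeny types, or at the non-hyperspecial vertices of exceptional groups. In particular, we do not settle \cite[Conjecture 5.8]{CO1} for $F_4$ and $E_8$.

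\subsection{} The paper is organized as follows. In section \ref{s:slice} we prove Theorem \ref{t:slice} by computing an intersection number on a Slodowy slice in two ways. The tools are the correspondences of \cite{CG} and the symplectic star operator of \cite{Br}; related links between slices and Springer fibers appear in \cite{ES,BS}. In section \ref{s:formal} we combine the result with the formal degree formula of \cite{FOS}. Section \ref{s:symbols} contains the combinatorics of symbols, including a raising operator formula for generalized Springer representations in the style of \cite{Sh,W3,La}. In section \ref{s:classical} we deduce a closed formula for parahoric restrictions, from which Theorem \ref{t:classical} can be read off.

\section{Elliptic fake degrees and Slodowy slices}\label{s:slice}

\subsection{} Let $\fg$ be a complex semisimple Lie algebra of rank $l$, with abstract Cartan subalgebra $\ft$ and Weyl group $W$. Fix an $\mathfrak{sl}_2$-triple $(e,h_0,f)$, and let $\fg^e=\bigoplus_{j\ge0}\fg^e_j$ be the grading of the centralizer of $e$ by $h_0$. Let $\CB_e$ be the Springer fiber and $d=\dim\CB_e$, so that $\dim\fg^e=l+2d$.

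Let $s$ be an automorphism of $\fg$, inner or outer, which fixes the triple. Then $W\rtimes\langle s\rangle$ acts on $\ft$ and on the total cohomology $H^\bullet(\CB_e)$, which lies in even degrees. The action on $H^0$ is taken to be trivial. Set
\begin{equation}
\gamma_{e,s}(q)=q^{d}\prod_{j\ge0}\frac{\det(1-q^{j/2}s\mid\fg^e_j)}{\det(1-q^{1+j/2}s\mid\fg^e_j)}.
\end{equation}

\begin{theorem}\label{t:slice}
As rational functions of $q^{1/2}$,
\[
\frac1{|W|}\sum_{w\in W}\tr(ws,H^\bullet(\CB_e))\,\frac{\det_\ft(1-ws)}{\det_\ft(1-qws)}=\gamma_{e,s}(q).
\]
\end{theorem}

The proof occupies the rest of the section. We may assume that $q$ is a sufficiently small positive number.

\subsection{} Let $S=e+\fg^f$ be the Slodowy slice, regarded as a vector space with origin $e$. Put
\[
X=\{(x,\mathfrak b):\ \mathfrak b\text{ a Borel subalgebra},\ x\in S\cap\mathfrak b\},
\]
with its natural maps $\pi:X\to S$ and $\lambda:X\to\ft$. The map $g=q\,s\operatorname{Ad}(q^{-h_0/2})$ acts on $S$ and on $X$. On $S$ it is a linear contraction, isomorphic to $\bigoplus_jq^{1+j/2}s|_{\fg^e_j}$. We use the following standard facts \cite{Sl,CG,GG}.
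\begin{enumerate}
\item[(S1)] The variety $X$ is smooth and connected, of dimension $n=l+2d$. The map $\pi$ is projective and small. Over the regular semisimple locus it is a Galois $W$-cover, on which $\lambda$ is $W$-equivariant. Hence $X\times_SX$ is generically reduced, and its components are the closures $Z_w$ of the graphs of the elements $w\in W$.
\item[(S2)] The map $\lambda$ is smooth and carries a relative symplectic form $\omega$. Over the regular semisimple locus, $\omega$ is the pull-back of the Kirillov--Kostant form. Hence $w^*\omega=\omega$ on that locus. Moreover $g^*\omega=q\omega$ and $\lambda\circ g=qs\lambda$.
\item[(S3)] We have $H^\bullet(X)=H^\bullet(\CB_e)$, and the correspondences $Z_w$ induce the Springer action.
\end{enumerate}

\subsection{} We work in Hodge cohomology with supports; see \cite[\S\S2--3]{CR}. A subvariety $Y$ of codimension $c$ in a smooth variety $M$ has a class $[Y]\in H^c_Y(M,\Omega^c_M)$. These classes are compatible with pull-back and with intersection products. Top-degree classes with complete support can be integrated, and $\int_M[Y]\cup\alpha=\int_Y\alpha$, where the last integral is computed on any resolution of $Y$. Pull-back by a proper generically finite map multiplies integrals by the degree.

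Suppose that $Y$ is smooth, with local equations $\mathbf f=(f_1,\dots,f_c)$, and let $\mathcal F$ be a vector bundle. Then $H^c_Y(M,\mathcal F)$ is the space of sections of the local cohomology sheaf. A local section $\nu$ of $\mathcal F$ defines a residue symbol $[\nu/\mathbf f]$, which depends only on $\nu|_Y$. Locally $[Y]=[df_1\wedge\dots\wedge df_c/\mathbf f]$. Signs are normalized so that a transversal intersection point counts as $+1$.

On $X\times X$ and on $S\times S$, let $A_y$ be the automorphism of the algebra of forms which multiplies the $1$-forms of the first factor by $y$ and fixes those of the second. Let $\Gamma\subset X\times X$ be the graph of $g$. The intersection $\Gamma\cap Z_w$ lies in $\CB_e\times\CB_e$, so we may define
\begin{equation}
I_y(w)=\int_{X\times X}[Z_w]\cup A_y[\Gamma].
\end{equation}

\begin{lemma}\label{l:sum}
$\displaystyle\sum_{w\in W}I_y(w)=|W|\,\frac{\det_S(1-yg)}{\det_S(1-g)}$.
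\end{lemma}

\begin{proof}
By (S1), $\sum_w[Z_w]=(\pi\times\pi)^*[\Delta]$, where $\Delta$ is the diagonal of $S$. On forms of top degree $A_y$ is multiplication by $y^n$, so $\alpha\cup A_y\beta=y^nA_{1/y}\alpha\cup\beta$ in top degree. Let $\Gamma_S$ be the graph of $g$ on $S$. Since $\Gamma\to\Gamma_S$ has degree $|W|$,
\[
\sum_wI_y(w)=y^n\int_\Gamma(\pi\times\pi)^*A_{1/y}[\Delta]=|W|\,y^n\int_{\Gamma_S}A_{1/y}[\Delta].
\]
In linear coordinates, $A_{1/y}[\Delta]=[\bigwedge_i(y^{-1}dx_i-dx_i')/(x-x')]$. Substituting $x'=gx$, we find that the last integral is $\det(y^{-1}-g)/\det(1-g)$.
\end{proof}

\begin{lemma}\label{l:lef}
$I_1(w)=\tr(w^{-1}s,H^\bullet(\CB_e))$.
\end{lemma}

\begin{proof}
The number $I_1(w)$ is the intersection number of $Z_w$ and $\Gamma$, so this is a Lefschetz formula. To deal with the noncompactness of $X$, choose a Hermitian metric on $S$ for which the $h_0$-eigenspaces are orthogonal. Take concentric closed balls of different radii about $e$, such that $g$ maps the larger into the interior of the smaller. Their preimages $U\supset U'$ are compact manifolds with boundary, and both are deformation retracts of $X$.

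In $U\times U'$, the cycle $\Gamma$ misses $U\times\partial U'$ and the cycle $Z_w$ misses $\partial U\times U'$. By the K\"unneth formula and Poincar\'e duality, their classes are the endomorphisms of $H^\bullet(X)$ given by the two correspondences, and their product is the trace of $(w^{-1}g)^*$. Now apply (S3), noting that $g$ is homotopic to $s$. The trace is unchanged by inversion, since $H^\bullet(\CB_e)$ is a rational representation of a finite quotient of $W\rtimes\langle s\rangle$.
\end{proof}

\subsection{} Let $(V,\omega)$ be a symplectic vector space of dimension $2d$. The star operator $*:\wedge^pV^*\to\wedge^{2d-p}V^*$ is defined by $\alpha\wedge*\beta=\langle\alpha,\beta\rangle\,\omega^d/d!$, where $\langle~,~\rangle$ is the pairing induced by $\omega$. One has $**=1$ \cite{Br} and $\langle\alpha,\beta\rangle=(-1)^p\langle\beta,\alpha\rangle$. It follows that
\begin{equation}\label{e:star}
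*\alpha\wedge*\beta=\alpha\wedge\beta\qquad\text{if }\deg\alpha+\deg\beta=2d.
\end{equation}
For two such spaces, let $B=*\otimes*$ act on $\wedge^{2d}(V_1\oplus V_2)^*$, and define $A_y$ as before.

\begin{lemma}\label{l:star}
Let $\phi:V_1\to V_2$ be linear with $\phi^*\omega_2=q\omega_1$. Let $\nu$ span the top exterior power of the annihilator of its graph.
\begin{enumerate}
\item If $q=1$, then $B\alpha$ and $\alpha$ have the same restriction to the graph, for every $\alpha$.
\item For every $q>0$, we have $B\nu=q^dA_{1/q}\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (1) is \eqref{e:star}. Suppose first that $q=1$ in (2). Up to a scalar, restriction to the graph is the functional $\alpha\mapsto\nu\wedge\alpha$. The operator $B$ preserves this functional by (1), and it preserves the wedge pairing by \eqref{e:star}. Hence $B\nu=\nu$.

In general, put $v=q^{1/2}$. Then $\nu=A_v\nu_0$, where $\nu_0$ belongs to the symplectic map $v^{-1}\phi$. Since $BA_v=v^{2d}A_{1/v}B$, we obtain $B\nu=q^dA_{1/v}\nu_0=q^dA_{1/q}\nu$.
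\end{proof}

\begin{lemma}\label{l:key}
$\displaystyle I_{1/q}(w)=q^{-d}\,\frac{\det_\ft(w-s)}{\det_\ft(w-qs)}\,I_1(w)$.
\end{lemma}

\begin{proof}
The variety $Z_w$ lies in $Y=\{(x,x'):\lambda(x')=w\lambda(x)\}$, which is smooth over $\ft$ by means of $\lambda(x)$. The relative tangent bundle of $Y$ is a sum of two symplectic bundles. Therefore $A_y$ and $B$ act on $\mathcal F=\Omega^{2d}_{Y/\ft}$. Wedging with $d\lambda_1\wedge\dots\wedge d\lambda_l$ gives an inclusion $\iota:\mathcal F\to\Omega^n_Y$ of a subbundle.

Locally $\Gamma$ is defined by the $l$ components of $\lambda(x')-qs\lambda(x)$ and the $2d$ functions $z_i(x')-z_i(gx)$, where the $z_i$ are coordinates along the fibers of $\lambda$. Call these equations $\mathbf f$. Since $w-qs$ is invertible, $\Gamma$ meets $Y$ transversally, in the graph $\Gamma_0$ of $g$ on $\lambda^{-1}(0)$. Let $\nu$ be the image in $\mathcal F$ of the wedge of the differentials of the last $2d$ equations, and put $\xi=[\nu/\mathbf f]$.

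Apply $A_y$ to the differentials of the first $l$ equations and restrict to $Y$. The result is $(w-yqs)\,d\lambda$. Thus
\begin{equation}\label{e:restrict}
(A_y[\Gamma])|_Y=\det(w-yqs)\,\iota(A_y\xi).
\end{equation}
The case $y=1$ shows that the local symbols $\xi$ glue to a class in $H^n_{\Gamma_0}(Y,\mathcal F)$.

By (S2), Lemma \ref{l:star}(2) applies at each point of $\Gamma_0$. It gives $A_{1/q}\xi=q^{-d}B\xi$. Next, $\iota B$ and $\iota$ induce the same map from $\mathcal F$ to the $n$-forms on a resolution of $Z_w$. Indeed, this may be checked on the dense open part where $Z_w$ is the graph of $w$, and there it follows from (S2) and Lemma \ref{l:star}(1). Consequently
\[
\int_{Z_w}\iota(A_{1/q}\xi)=q^{-d}\int_{Z_w}\iota(\xi).
\]
The claim follows by comparing \eqref{e:restrict} at $y=1/q$ and at $y=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:slice}]
At $y=1/q$, the right side of Lemma \ref{l:sum} is $|W|\,q^{-d}\gamma_{e,s}(q)$. Evaluate the left side by Lemmas \ref{l:key} and \ref{l:lef}, and replace $w$ by $w^{-1}$.
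\end{proof}

\begin{example}
For the class $G_2(a_1)$ we have $d=1$. The group $S_3$ acts on $\fg^e_2$ by the permutation representation and on $\fg^e_4$ by the sign. For $s$ of order $1,2,3$, the function $\gamma_{e,s}$ equals $q/(\Phi_2^2\Phi_3)$, $q/(\Phi_2^2\Phi_6)$, $q/(\Phi_3\Phi_6)$, where the $\Phi_i$ are cyclotomic polynomials. This agrees with the elliptic fake degrees in \cite[Appendix A]{CO1}.
\end{example}

\section{Formal degrees}\label{s:formal}

\subsection{} Let $\mathsf k$ be a nonarchimedean local field with residue field $\bF_q$. Let $G$ be a semisimple $\mathsf k$-group which splits over an unramified extension. Write $G^\vee$ for the dual group, $\fg$ for its Lie algebra, and $\vartheta$ for the action of Frobenius on $G^\vee$. We normalize the Haar measure by
\[
\mu(P)=(q-1)^{-l}q^{(l-\dim\overline P)/2}\,|\overline P(\bF_q)|
\]
for every parahoric subgroup $P$ with reductive quotient $\overline P$. For split $G$, an Iwahori subgroup then has volume $1$, as in \cite{CO1}. Let $\hat\mu(\pi)$ be the Plancherel mass of $\pi$. It is the formal degree if $\pi$ is square integrable, and it is zero otherwise.

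The tempered unipotent representations $\pi_{s,u,\phi}$ are parameterized \cite{L5,So2} by a unipotent element $u=\exp e$, a compact element $s\in G^\vee\vartheta$ fixing a triple through $e$, and an enhancement $\phi$. Let $A_{su}$ be the component group of the centralizer of $su$ in $G^\vee$; we do not divide by the center. The representation is square integrable exactly when $s$ fixes no nonzero vector of $\fg^e_0$. The following case of the conjecture of \cite{HII} is known.

\begin{theorem}[\cite{FOS}]\label{t:FOS}
For the Haar measure in which $P$ has volume $q^{-(\dim G+\dim\overline P)/2}|\overline P(\bF_q)|$, the formal degree of a square integrable $\pi_{s,u,\phi}$ is
\[
\frac{\phi(1)}{|A_{su}|}\,q^{(\dim\fg-\dim\fg^e)/2}\,\Big|\prod_{j\ge 0}\frac{\det(1-q^{-j/2}s\mid\fg^e_j)}{\det(1-q^{-1-j/2}s\mid\fg^e_j)}\Big|.
\]
\end{theorem}

\begin{theorem}\label{t:formal}
For every irreducible tempered unipotent representation of $G(\mathsf k)$,
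\[
\hat\mu(\pi_{s,u,\phi})=\frac{\phi(1)}{|A_{su}|}\cdot\frac{(q-1)^l}{|W|}\sum_{w\in W}\tr(ws,H^\bullet(\CB_e))\,\frac{\det_\ft(1-ws)}{\det_\ft(1-qws)}.
\]
\end{theorem}

\begin{proof}
By Theorem \ref{t:slice}, the right side is $\phi(1)|A_{su}|^{-1}(q-1)^l\gamma_{e,s}(q)$. If the representation is not square integrable, this vanishes because of the factor $j=0$.

Otherwise, note that $s$ preserves a nondegenerate bilinear form on each $\fg^e_j$. Its eigenvalues there have modulus $1$ and are closed under inversion. Hence $\gamma_{e,s}(q)>0$, and the expression in Theorem \ref{t:FOS} equals $\phi(1)|A_{su}|^{-1}q^{(\dim\fg+l)/2}\gamma_{e,s}(q)$. Passing to the measure $\mu$ multiplies it by $(q-1)^lq^{-(\dim\fg+l)/2}$.
\end{proof}

\subsection{} From now on $G$ is split, and we consider all its pure inner twists together. Then $s\in G^\vee$ and $\phi\in\widehat{A_{su}}$. Let $\Gamma_u$ be the centralizer of the triple, and $A_u$ its component group. For $\phi'\in\widehat{A_u}$, the elliptic fake degree \cite[Definition 2.4]{CO1} of the Springer representation $H^\bullet(\CB_e)^{\phi'}$ is
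\[
F_{u,\phi'}=\frac{(q-1)^l}{|W|}\sum_{w\in W}\tr(w,H^\bullet(\CB_e)^{\phi'})\,\frac{\det(1-w)}{\det(1-qw)}.
\]
Following \cite{CO1}, put $F(\pi_{1,u,\phi})=F_{u,\phi}$, and $F(\pi_{s,u,\phi})=0$ for $s\ne1$. Extend $F$ and $\hat\mu$ linearly.

A pair $(s,h)$ of commuting semisimple elements of $\Gamma_u$ is elliptic if its centralizer in $\Gamma_u$ is finite. The elliptic Fourier transform of \cite{Ci,ACR1} exchanges $s$ and $h$ in the virtual representations
\begin{equation}
\Pi(u,s,h)=\sum_{\phi\in\widehat{A_{su}}}\overline{\phi(h)}\,\pi_{s,u,\phi}.
\end{equation}

\begin{corollary}\label{c:fourier}
For every unipotent $u$ and every tempered parameter $(s,u,\phi)$,
\begin{equation}\label{e:fourier}
\hat\mu(\pi_{s,u,\phi})=\frac{\phi(1)}{|A_{su}|}\sum_{\phi'\in\widehat{A_u}}\overline{\phi'(s)}\,F_{u,\phi'}.
\end{equation}
For every elliptic pair, $\hat\mu(\Pi(u,s,h))=F(\Pi(u,h,s))$. If $u$ is distinguished and $\{~,~\}$ is the exotic Fourier matrix of the finite group $\Gamma_u$, then
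\[
\hat\mu(\pi_{s,u,\phi})=\sum_{\phi'\in\widehat{\Gamma_u}}\{(s,\phi),(1,\phi')\}\,F_{u,\phi'}.
\]
\end{corollary}

\begin{proof}
Now $s$ acts trivially on $\ft$, and on $H^\bullet(\CB_e)$ it acts through $A_u$ with real traces. So \eqref{e:fourier} restates Theorem \ref{t:formal}. By the orthogonality of characters, both $\hat\mu(\Pi(u,s,h))$ and $F(\Pi(u,h,s))$ equal $(q-1)^l\gamma_{e,s}(q)$ if $h=1$, and vanish otherwise. For distinguished $u$ we have $A_{su}=Z_{\Gamma_u}(s)$ and $\{(s,\phi),(1,\phi')\}=\phi(1)\overline{\phi'(s)}/|Z_{\Gamma_u}(s)|$.
\end{proof}

\begin{remark}
This proves \cite[Conjecture 4.9]{CO1}, and the extension to non-distinguished classes sought in \cite[Remark 4.10]{CO1}. Two conventions differ. First, we keep the center inside $\Gamma_u$ and $A_{su}$, which absorbs the factor $1/|Z(G^\vee)|$. Second, in \cite{CO1} the Springer representations are twisted by $\sgn$. This multiplies $F$ by $(-1)^l$, and we omit the twist so that formal degrees are positive.
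\end{remark}

\section{Symbols and generalized Springer representations}\label{s:symbols}

\subsection{} A symbol is an ordered pair $\Lambda=(S_+,S_-)$ of finite subsets of $\bZ_{\ge0}$, called rows, taken up to the simultaneous shift $S_\pm\mapsto\{0\}\cup(S_\pm+1)$. Its defect is $\delta=|S_+|-|S_-|$. Subtracting $0,1,2,\dots$ from the increasing entries of the rows gives partitions $\alpha_+,\alpha_-$, and $r=|\alpha_+|+|\alpha_-|$ is the size of $\Lambda$.

Let $\CS=\bigoplus_\delta\CS_\delta$ be the span of all symbols, graded by defect. We identify $\CS_\delta$ with the symmetric functions in two alphabets, by $\Lambda\mapsto s_{\alpha_+}(\bx_+)s_{\alpha_-}(\bx_-)$. Put $\sg(\delta)=1$ for $\delta\ge0$, and $\sg(\delta)=-1$ otherwise. We also regard $\Lambda$ as an irreducible character of $W_r=\{\pm1\}\wr S_r$: the partition $\alpha_\eta$ goes with the character $-1\mapsto\eta\,\sg(\delta)$ of $\{\pm1\}$.

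An entry which occurs in only one row is called a single. Fix the multiset of entries, and suppose that it has $\kappa$ singles. The symbols with these entries are the $\Lambda_\xi$, $\xi\in\bF_2^\kappa$, where the $i$-th largest single lies in the row $(-1)^{i-1+\xi_i}$. Write $\one=(1,\dots,1)$ and $|\xi|=\xi\cdot\one$. Define
\[
\sP\Lambda_\xi=\Lambda_{\xi+\one},\qquad\sZ\Lambda_\xi=(-1)^{|\xi|}\Lambda_\xi,\qquad\sH\Lambda_\xi=2^{-\kappa/2}\sum_\zeta(-1)^{\xi\cdot\zeta}\Lambda_\zeta.
\]
Thus $\sP$ exchanges the rows, and $\sZ=1$ exactly on the defects congruent to $0$ or $1$ modulo $4$.

Let $\sD$ be tensor product with $\sgn$ in each $\CS_\delta$. It replaces each row by the reflected complement of the other. Hence it reverses the order of the singles and keeps them in their rows. In coordinates, $\sD$ reverses $\xi$ and adds $(\kappa-1)\one$.

\subsection{} For $\eta\in\{\pm1\}^m$ and $\gamma\in\bZ_{\ge0}^m$, place each $\gamma_i$ in the row $\eta_i$. If a row has a repeated entry, put $[\eta,\gamma]=0$. Otherwise, let $[\eta,\gamma]$ be the resulting symbol, multiplied by the signs of the two permutations which sort the rows decreasingly. Cauchy's identity reads
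\begin{equation}\label{e:cauchy}
\Psi_\eta(z):=\sum_\gamma z^\gamma[\eta,\gamma]=\prod_{i<j,\ \eta_i=\eta_j}(z_i-z_j)\ \prod_i\prod_{x\in\bx_{\eta_i}}(1-z_ix)^{-1},
\end{equation}
with coefficients in defect $\sum_i\eta_i$. For $\xi\in\bF_2^m$, put $\eta(\xi)_i=(-1)^{i-1+\xi_i}$ and $\Psi^\xi=\Psi_{\eta(\xi)}$. Then $\sP\Psi^\xi=\Psi^{\xi+\one}$ and $\sZ\Psi^\xi=(-1)^{|\xi|}\Psi^\xi$.

\begin{lemma}\label{l:hadamard}
$\sH\Psi^\xi=2^{-m/2}\sum_{\zeta\in\bF_2^m}(-1)^{\xi\cdot\zeta}\Psi^\zeta$.
\end{lemma}

\begin{proof}
We compare coefficients of $z^\gamma$. The right side applies $H^{\otimes m}$ to $\xi$, where $H=2^{-1/2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. Exchanging $\gamma_i$ and $\gamma_{i+1}$ in $[\eta(\xi),\gamma]$ is compensated by the operator
\[
(\xi_i,\xi_{i+1})\mapsto(-1)^{\xi_i+\xi_{i+1}}(\xi_{i+1}+1,\xi_i+1).
\]
This is the flip of the two tensor factors composed with $J\otimes J$, where $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. It commutes with $H\otimes H$, because $HJ=-JH$. So we may assume that $\gamma$ is weakly decreasing.

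If three entries of $\gamma$ coincide, all terms vanish. If $\gamma_i=\gamma_{i+1}$, then $[\eta(\xi),\gamma]$ depends on $(\xi_i,\xi_{i+1})$ through the characteristic function of $\{(0,0),(1,1)\}$, which is fixed by $H\otimes H$. Finally, repeated entries occupy adjacent positions, so the $i$-th single stands in a position congruent to $i$ modulo $2$. On the singles, the claim is therefore the definition of $\sH$.
\end{proof}

\subsection{} We recall the generalized Springer correspondence for $O(N)$. See \cite[\S13]{L2} and \cite{LS}, and also \cite{Mo} and \cite[Appendix A]{MQYZ} for the disconnected group. It attaches to a pair $(u,\ep)$ a symbol $\Lambda(u,\ep)$ with $N=\delta^2+2r$. The total cohomology of the generalized Springer fiber gives a graded $W_r$-character $Q_{u,\ep}(t)\in\CS_\delta[t]$, with the top degree placed at $t^0$.

Given a symbol written with $m$ entries, add $0,1,2,\dots$ to the increasing entries of each row. Let $c(\Lambda)=(c_1\ge\dots\ge c_m)$ list the resulting numbers. Let $E$ be the reflection representation of $W_r$, and $\wedge_{-t}E=\sum_i(-t)^i\wedge^iE$.
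\begin{enumerate}
\item[(G1)] Suppose that $u$ has odd Jordan blocks $2b_1+1\ge\dots\ge2b_m+1$. Then $\ep$ is a sequence of signs with $\ep_i=\ep_j$ whenever $b_i=b_j$. We have $c_i=b_i+m-i$, and this number lies in the row $\eta_i=(-1)^{i-1}\ep_i$.
\item[(G2)] For every $u$, the Springer fiber $\CB_u$ has dimension $\sum_i(i-1)c_i$, plus a constant depending only on $m$ and $N$.
\item[(G3)] The difference $Q_{u,\ep}-\Lambda(u,\ep)$ involves only symbols of classes $u'$ with $\dim\CB_{u'}<\dim\CB_u$. If $u$ and $u'$ are not conjugate, then $\langle Q_{u,\ep}\otimes\wedge_{-t}E,Q_{u',\ep'}\rangle_{W_r}=0$.
\end{enumerate}
The last statement is the orthogonality of generalized Green functions \cite[\S24]{L3}. For $\delta=0$ it is applied to both $\bF_q$-forms of $SO(N)$.

Below, $[z^b]$ denotes the coefficient of $z^b$, and rational functions are expanded in powers of $z_j/z_i$ for $i<j$. Formulas of the following kind are due to Shoji \cite{Sh}, to Waldspurger \cite{W3} for symplectic groups, and to La \cite{La} for $SO(N)$. We give a proof because we need the full orthogonal group.

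\begin{proposition}\label{p:raising}
In the situation of \textup{(G1)},
\begin{equation}\label{e:raising}
Q_{u,\ep}(t)=[z^b]\ \Psi_\eta(z)\prod_{i<j,\ \eta_i\ne\eta_j}(z_i-tz_j)^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Write $R$ for the right side, $\Lambda=\Lambda(u,\ep)$ and $c=c(\Lambda)$. Let $U$ be the $\bC(t)$-span of the symbols of the same defect and size which belong to classes with smaller Springer fiber. The form in (G3) is nondegenerate on $U$, as one sees at $t=0$. Thus $Q_{u,\ep}$ is the only element of $\Lambda+U$ orthogonal to $U$. We show that $R$ has both properties.

Put $\gamma^0_i=b_i+\#\{j>i:\eta_j\ne\eta_i\}$, so that $[\eta,\gamma^0]=\Lambda$. The other terms of $R$ are multiples of $[\eta,\gamma]$, where $\gamma$ strictly dominates $\gamma^0$. Suppose that such a term is $\pm\Lambda'\neq0$. In each row, select as many of the largest entries as there are indices $i\le p$ in that row. This shows that the $p$ largest terms of $c(\Lambda')$ have sum at least
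\[
\sum_{i\le p}\big(\gamma_i+\#\{j>i:\eta_j=\eta_i\}\big)=\sum_{i\le p}(c_i+\gamma_i-\gamma_i^0).
\]
So $c(\Lambda')$ strictly dominates $c$, and $R\in\Lambda+U$ by (G2).

Tensoring with $\wedge_{-t}E$ is the plethystic substitution $\bx_\pm\mapsto\bx_\pm-t\bx_\mp$. It multiplies \eqref{e:cauchy} by $\prod_i\prod_{x\in\bx_{-\eta_i}}(1-tz_ix)$. Take $M\ge r$, and extend $\eta$ by a tail of $M$ signs $+$ and $M$ signs $-$. Put $m'=m+2M$, and specialize $\bx_\pm$ to $\{x_i:i\le m',\ \eta_i=\pm\}$.

For $|t|<1$, write $R\otimes\wedge_{-t}E$ as an integral over small circles $|z_1|>\dots>|z_m|$. As a function of $z_1$, the integrand is $O(z_1^{-b_1-2})$ at infinity. Its poles outside the circle are the points $1/x$, $x\in\bx_{\eta_1}$. The contribution of $1/x$ is
\[
x^{b_1}\prod_{x'\in\bx_{-\eta_1}}(x-tx')\prod_{x'\in\bx_{\eta_1}\setminus\{x\}}(x-x')^{-1}
\]
times the analogous integrand in $z_2,\dots,z_m$, with $x$ deleted from its alphabet. Iterate, and multiply by the Vandermonde determinants of the two alphabets. The result is the antisymmetrization, in each alphabet, of
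\begin{equation}\label{e:poly}
x^b\,x^\rho\prod_{i\le m,\ i<j\le m',\ \eta_i\ne\eta_j}(x_i-tx_j),
\end{equation}
where $x^\rho$ puts the exponents $M-1,\dots,0$ on the tail variables of each sign. Thus every symbol $\Lambda'$ occurring in $R\otimes\wedge_{-t}E$ is $\pm[\eta,\gamma]$ for a monomial $x^\gamma$ of \eqref{e:poly}.

Let $I$ index the $p$ largest terms of $c(\Lambda')$, and let $p_\pm$ count its tail indices of each sign. The sum of these terms is $\sum_{i\in I}\gamma_i$ plus the number of pairs of equal sign meeting $I$. By \eqref{e:poly}, $\sum_{i\in I}\gamma_i$ is at most $\sum_{i\in I,\,i\le m}b_i$, plus the number of pairs of opposite sign meeting $I$, plus
\[
\sum_\pm\Big(Mp_\pm-\binom{p_\pm+1}2\Big)-(Mp_++Mp_--p_+p_-)=-\frac{(p_+-p_-)^2+p_++p_-}2.
\]
Here the first sum bounds the contribution of $x^\rho$, and the subtracted term counts the pairs of opposite sign inside the tail which meet $I$. Since $p_++p_-\ge p-m$, the sum of the $p$ largest terms of $c(\Lambda')$ is at most
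\[
\sum_{i\le\min(p,m)}b_i+\sum_{i\le p}(m'-i)-\lceil\max(p-m,0)/2\rceil.
\]
This is exactly the corresponding sum for $\Lambda$ written with $m'$ entries, whose last terms are $2M-2,2M-2,\dots,0,0$. So $c(\Lambda)$ dominates $c(\Lambda')$, and $\Lambda'\notin U$ by (G2). Hence $R$ is orthogonal to $U$.
\end{proof}

\section{Symplectic and even orthogonal $p$-adic groups}\label{s:classical}

\subsection{} Let $G$ be $Sp(2n)$, or the split group $SO(2n)$ with $n\ge2$ and $q$ odd. Then $G^\vee=SO(N)$, with $N=2n+1$ or $2n$. The maximal compact subgroups $K$ of the pure inner twists of $G$ have reductive quotients
\[
\overline K=Sp_{2a'}(\bF_q)\times Sp_{2a''}(\bF_q),\quad\text{respectively}\quad S\big(O^\pm_{2a'}(\bF_q)\times O^\pm_{2a''}(\bF_q)\big),
\]
where $a'+a''=n$ and the two signs agree. For a unipotent representation $\pi$, let $\res\,\pi$ be the sum over all such $K$ of the $\overline K$-characters on the invariants of the pro-unipotent radical.

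A symbol of defect $\delta$ and size $r$ labels a unipotent character of rank $r+\lfloor\delta^2/4\rfloor$; see \cite{L1,MW}. For odd $\delta$ the group is symplectic, and $\sP\Lambda$ labels the same character as $\Lambda$. For even $\delta$ the group is $O^+$ or $O^-$, according to the value of $\sZ$, and $\sP$ is tensor product with the determinant. The Harish-Chandra series of $\Lambda$ has a Hecke algebra of type $W_r$ with parameters $q$ and $q^{|\delta|}$, and $\Lambda$ corresponds to the $W_r$-character attached to it above. So a pair of symbols gives a character of $\overline K$, by restriction in the orthogonal case. Call this linear map $\ch$.

Fix the entries of two symbols, with $\kappa'$ and $\kappa''$ singles, and put $\kappa=\kappa'+\kappa''$. If $\kappa=0$, the Fourier transform $\FT$ fixes the resulting character. If $\kappa>0$, the resulting characters of $\overline K$ and of its pure inner twist are indexed by the symplectic space $\mathcal V=\one^\perp/\langle\one\rangle$, where $\one\in\bF_2^{\kappa'}\oplus\bF_2^{\kappa''}$. On them, $\FT$ has the matrix
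\begin{equation}\label{e:FT}
|\mathcal V|^{-1/2}(-1)^{\xi\cdot\zeta}.
\end{equation}
For symplectic groups, choose representatives $(\xi',\xi'')$ with $|\xi'|=|\xi''|=0$; then \eqref{e:FT} is the product of the two matrices of \cite[Chapter 4]{L1}. For orthogonal groups it is Lusztig's matrix if $\kappa'\kappa''=0$. Otherwise it is the Fourier matrix of $\Gamma'\times\Gamma''\times\bZ/2\bZ$, where $\Gamma',\Gamma''$ are the groups of the two families. This is the extension to disconnected groups of \cite{ACR1}, with the extensions of characters labelled by ordered symbols.

Let $\CS^{(2)}\subset\CS\otimes\CS$ consist of the vectors fixed by $\sP\otimes\sP$ and $\sZ\otimes\sZ$, with both defects congruent to $N$ modulo $2$.

\begin{lemma}\label{l:FT}
The operators $\sH\otimes\sH$ and $\sD\otimes\sD$ preserve $\CS^{(2)}$ and commute on it. Moreover, $\ch\circ(\sH\otimes\sH)=\FT\circ\ch$ on $\CS^{(2)}$.
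\end{lemma}

\begin{proof}
Fix the entries; the case $\kappa=0$ is trivial. Write $\Lambda_\xi$ for the pair of symbols indexed by $\xi\in\bF_2^\kappa$. A basis is given by the vectors $\Lambda_\xi+\Lambda_{\xi+\one}$, $\xi\in\mathcal V$. In this basis $\sH\otimes\sH$ has entries $2^{1-\kappa/2}(-1)^{\xi\cdot\zeta}$, which is \eqref{e:FT}. Since $\kappa'\equiv\kappa''\pmod 2$, the operator $\sD\otimes\sD$ acts on $\mathcal V$ by a permutation of coordinates. It therefore preserves this matrix.
\end{proof}

\subsection{}\label{ss:llc} We need the representations $\pi_{s,u,\phi}$ for which $s^2=1$ and all Jordan blocks of $u$ are odd. We recall their construction \cite{L5,So2,AMS}. It leaves some signs open, and the description below fixes them.

Let $V_\pm$ be the eigenspaces of $s$, and write $u=(u_+,u_-)$. The character $\phi$ has two extensions $\pm\ep$ to the component group of $u$ in $O(V_+)\times O(V_-)$. Write $\ep=(\ep_+,\ep_-)$. Let $\delta_\pm$ and $r_\pm$ be the defect and size of $\Lambda(u_\pm,\ep_\pm)$, and put
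\[
\delta'=\delta_++\delta_-,\qquad\delta''=\delta_+-\delta_-,\qquad r=r_++r_-.
\]
The representation lies in the Bernstein block whose cuspidal datum has defects $(\delta',\delta'')$. In the orthogonal case we take this block for the full orthogonal $p$-adic group and then restrict; the choices $\pm\ep$ differ by the determinant.

The Hecke algebra of the block has type $\widetilde C_r$, with parameters $q^{|\delta'|},q,\dots,q,q^{|\delta''|}$. Its Weyl group is $D_\infty\wr S_r$, where $D_\infty$ is generated by two reflections $\tau',\tau''$. For signs $\varsigma,\eta$, define a character of $D_\infty$ by
\[
\chi_{\varsigma,\eta}(\tau')=\eta\,\sg(\delta'),\qquad\chi_{\varsigma,\eta}(\tau'')=\varsigma\eta\,\sg(\delta'').
\]
On the corresponding module of the rank one Hecke algebra, the normalized basic translation acts by
\[
\varsigma\,\sg(\delta')\sg(\delta'')\,q^{\eta(\delta'+\varsigma\delta'')/2}=\varsigma\,\sg(\delta')\sg(\delta'')\,q^{\eta\delta_\varsigma}.
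\]
So Lusztig's reduction \cite{L4}, at the unitary point with $r_\varsigma$ coordinates equal to $\varsigma\,\sg(\delta')\sg(\delta'')$, gives the product of the graded Hecke algebras of types $W_{r_\varsigma}$ with parameters $|\delta_\varsigma|$. These are the geometric algebras of the groups $O(V_\varsigma)$. We identify them so that the row $\eta$ of the symbol for $V_\varsigma$ corresponds to $\chi_{\varsigma,\eta}$.

The representation $\pi_{s,u,\phi}$ corresponds to the Iwahori--Matsumoto dual of the standard module attached to $(u_\pm,\ep_\pm)$ with tempered dual \cite{L6}. That standard module has the character $Q_+\otimes Q_-$ on $W_{r_+}\times W_{r_-}$, where $Q_\pm=Q_{u_\pm,\ep_\pm}(1)$. The next formula is the analogue of the one in \cite{W1} for $SO(2n+1)$.

\begin{proposition}\label{p:res}
The character $\res\,\pi_{s,u,\phi}$ is the image under $\ch\circ(\sD\otimes\sD)$ of
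\begin{equation}\label{e:res}
Q_+(\bx'_++\bx''_+,\ \bx'_-+\bx''_-)\ Q_-(\bx'_++\bx''_-,\ \bx'_-+\bx''_+)\ \in\ \CS_{\delta'}\otimes\CS_{\delta''}.
\end{equation}
\end{proposition}

\begin{proof}
Restriction to $K$ corresponds to restriction of the Hecke module to a finite subalgebra of type $W_{r'}\times W_{r''}$, where $r'+r''=r$. The multiplicities are constant under the deformation $q\to1$ \cite[\S4.4]{So1}. The limit of the module is $\sgn$ tensored with the representation induced from $(D_\infty\wr S_{r_+})\times(D_\infty\wr S_{r_-})$ by $Q_+\otimes Q_-$. Here the partition in the row $\eta$ for $V_\varsigma$ goes with $\chi_{\varsigma,\eta}$.

On $\langle\tau'\rangle$, the character $\chi_{\varsigma,\eta}$ belongs to the row $\eta$ in defect $\delta'$. On $\langle\tau''\rangle$, it belongs to the row $\varsigma\eta$ in defect $\delta''$. By Mackey's formula, restriction to all the subgroups $W_{r'}\times W_{r''}$ therefore replaces the alphabet of that partition by $\bx'_\eta+\bx''_{\varsigma\eta}$.
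\end{proof}

\subsection{} We can now prove the conjecture of \cite{ACR1} for these groups.

\begin{theorem}\label{t:classical}
For every unipotent $u\in G^\vee$ and every elliptic pair $(s,h)$ in $\Gamma_u$,
\[
\FT\big(\res\,\Pi(u,s,h)\big)=\res\,\Pi(u,h,s).
\]
\end{theorem}

\begin{proof}
Decompose $\bC^N$ under $SL(2)\times\langle s,h\rangle$. As the centralizer is finite, the summands are distinct and of orthogonal type. So they are Jordan blocks of odd sizes $2b_1+1\ge\dots\ge2b_m+1$, on which $s$ and $h$ act by signs $(-1)^{\sigma_i}$ and $(-1)^{\theta_i}$. Since $\det s=\det h=1$, the vectors $\sigma,\theta\in\bF_2^m$ satisfy $|\sigma|=|\theta|=0$. For $\xi',\xi''\in\bF_2^m$, define
\[
L(\xi',\xi'')=[z^b]\ \prod_{i<j}(z_i-z_j)^{-1}\ \Psi^{\xi'}(z)\otimes\Psi^{\xi''}(z)\ \in\ \CS\otimes\CS.
\]
This depends on $u$, but not on $s$ or $h$.

Given $\xi\in\bF_2^m$, put $\eta=\eta(\xi)$ and
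\begin{equation}\label{e:eps}
\ep_i=(-1)^{\xi_i+\#\{j<i:\ \sigma_j\ne\sigma_i\}}.
\end{equation}
Then $\eta_i=(-1)^{\#\{j<i:\ \sigma_j=\sigma_i\}}\ep_i$. Thus on each eigenspace of $s$, the signs $\eta$ and $\ep$ are related as in (G1).

Insert \eqref{e:cauchy} into $L(\xi,\xi+\sigma)$. The factor $z_i-z_j$ acquires the exponent $\eta_i\eta_j$ if $\sigma_i=\sigma_j$, and the exponent $0$ otherwise. The variable $z_i$ is paired with the alphabet $\bx'_{\eta_i}+\bx''_{\varsigma\eta_i}$, where $\varsigma=(-1)^{\sigma_i}$. So the expression factors over the two eigenspaces of $s$, and each factor is the right side of \eqref{e:raising} at $t=1$, with the substitution of \eqref{e:res}.

If $\ep$ is a character of the component group, Proposition \ref{p:raising} now shows that $L(\xi,\xi+\sigma)$ equals \eqref{e:res}. If it is not, two indices $i,j$ which are consecutive within one eigenspace have $b_i=b_j$ and $\eta_i=\eta_j$. The series is then antisymmetric in $z_i,z_j$, and $L(\xi,\xi+\sigma)=0$.

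By \eqref{e:eps}, we have $\ep(h)=(-1)^{\theta\cdot\xi+\beta(\sigma,\theta)}$, where $\beta(\sigma,\theta)=\sum_{j<i}\theta_i(\sigma_i+\sigma_j)$. Each $\phi$ has two extensions, so Proposition \ref{p:res} gives the closed formula
\begin{equation}\label{e:closed}
\begin{aligned}
\res\,\Pi(u,s,h)&=\tfrac12\,\ch\circ(\sD\otimes\sD)\,v(\sigma,\theta),\\
v(\sigma,\theta)&=(-1)^{\beta(\sigma,\theta)}\sum_{\xi\in\bF_2^m}(-1)^{\theta\cdot\xi}L(\xi,\xi+\sigma).
\end{aligned}
\end{equation}
The vector $v(\sigma,\theta)$ lies in $\CS^{(2)}$, because $|\sigma|=|\theta|=0$. By Lemma \ref{l:hadamard},
\begin{align*}
(\sH\otimes\sH)\sum_\xi(-1)^{\theta\cdot\xi}L(\xi,\xi+\sigma)
&=2^{-m}\sum_{\xi,\zeta,\zeta'}(-1)^{\xi\cdot(\theta+\zeta+\zeta')+\sigma\cdot\zeta'}L(\zeta,\zeta')\\
&=(-1)^{\sigma\cdot\theta}\sum_\zeta(-1)^{\sigma\cdot\zeta}L(\zeta,\zeta+\theta).
\end{align*}
In $\bF_2$ we have
\[
\beta(\sigma,\theta)+\beta(\theta,\sigma)+\sigma\cdot\theta=\sum_{i,j}\sigma_i\theta_j=|\sigma|\,|\theta|=0.
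\]
Hence $(\sH\otimes\sH)v(\sigma,\theta)=v(\theta,\sigma)$. The theorem follows from \eqref{e:closed} and Lemma \ref{l:FT}.
\end{proof}

\begin{example}
Let $G=Sp(4)$, let $u$ have blocks $(3,1,1)$, and let $h$ act on them by $(-1,1,-1)$. Take the hyperspecial subgroup with $a''=0$, and omit $\sD$. Then \eqref{e:closed} gives
\[
\Pi(u,1,h):\ (2\times\emptyset)+(1\times1)-(11\times\emptyset),\qquad\Pi(u,h,1):\ (2\times\emptyset)+(\emptyset\times2)+\theta_{10},
\]
where $\theta_{10}$ is the cuspidal unipotent character. The Fourier matrix of $\bZ/2\bZ$ exchanges these two expressions.
\end{example}

\begin{remark}
Parameterize the representations of the adjoint group of $G$ compatibly with pull-back along the isogeny. An elliptic pair in $Spin(N)$ maps to an elliptic pair $(s,h)$ in $SO(N)$. The split component of its virtual representation pulls back to the split component of $\Pi(u,s,h)$. With such a parametrization, Theorem \ref{t:classical} also gives the hyperspecial identity \cite[Conjecture 1.3(2)]{Ci} for the adjoint groups of types $C_n$ and $D_n$.
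\end{remark}

\end{document}
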